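\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\scl}{sc}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{Well-Conditioned Oblivious Perturbations with Three Entries per Row}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a random perturbation with three non-zero entries in each row and column, built from random permutations and signs, reduces the condition number of any deterministic $n\times n$ matrix to a polynomial in $n$. For any $\gamma>0$, a larger constant number of entries gives condition number $O(n^{1+\gamma})$, close to that of dense Gaussian noise. The same argument gives quantitative invertibility of random regular digraphs of every fixed degree $d\ge3$: for $|z|<\sqrt d$, the adjacency matrix shifted by $z$ has smallest singular value at least $n^{-1}(\log n)^{-C}$ with probability tending to one. The conjectured order is $n^{-1}$.

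The proof uses a single transposition to reduce the problem to the joint anti-concentration of a column and a row of the inverse. We obtain this anti-concentration from entropy inequalities that hold for an arbitrary bounded deterministic shift.
\end{abstract}

\maketitle

\section{Introduction.}

A small amount of random noise moves a matrix away from singularity. For Gaussian noise this was quantified by Sankar, Spielman and Teng \cite{SST}, and it is the starting point of smoothed analysis in numerical linear algebra. An algorithm can also add the noise on purpose, in exchange for a small backward error. Chenakkod, Derezi\'nski, Dong and Rudelson \cite{CDDR} formalized what such an algorithm needs.

\begin{definition}[\cite{CDDR}]
A random $n\times n$ matrix $R$ is a $(\kappa,\e,\delta)$-perturbation if, for each deterministic $A$ with $\|A\|=1$, with probability at least $1-\delta$ we have $\|R\|\le1$ and the condition number of $A+\e R$ is at most $\kappa$.
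\end{definition}

For fixed $\e$ and $\delta$, a Gaussian matrix attains $\kappa=O(n)$. So does the construction of \cite{CDDR}, which needs only $O(n\log n)$ random bits. Both are dense, so they destroy any sparsity of the input. Sparse noise has been harder to analyze. Tao and Vu \cite{TV} obtain a polynomial $\kappa$ with $n^{\theta}$ entries per row, for any fixed $\theta>0$. Shah, Srivastava and Zeng \cite{SSZ} reduce this to a power of $\log n$, with a superpolynomial $\kappa$. If positions are chosen independently, then fewer than $\log n$ entries per row leave some rows empty. This leads to the question:
\begin{center}
\textit{Can a bounded number of random entries per row make every matrix well conditioned?}
\end{center}

\subsection{Main result.}
We show that three entries are enough.

\begin{theorem}\label{t:main}
Let $d\ge3$ and $\e,\delta\in(0,1)$. For all sufficiently large $n$, there is a $(\kappa,\e,\delta)$-perturbation with at most $d$ non-zero entries in each row and column, and
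\[
\kappa= C(d,\e,\delta)\,n^{1+\gamma},\qquad \gamma=500\,\frac{\log(4\e^{-1}\log d)}{\log d}.
\]
It is generated from $d$ uniform permutations and $2n$ random signs.
\end{theorem}

The perturbation takes linear space and is applied to a vector in linear time. For fixed $\e$ the exponent tends to $1$ as $d$ grows. It has to depend on $\e$: every perturbation with $d$ entries per column has exponent at least $\log(1/\e)/\log d$ (Proposition \ref{p:lower}).

\subsection{Application: Random regular digraphs of fixed degree.}
Let $\mathcal A_{n,d}$ be uniform among the $n\times n$ matrices with entries in $\{0,1\}$ and all row and column sums equal to $d$. It is the adjacency matrix of a random $d$-regular digraph, with loops allowed. For fixed $d\ge3$, Huang \cite{Huang} and M\'esz\'aros \cite{Mesz} proved that it is invertible with probability tending to one. They work modulo primes, and the resulting bound on the smallest singular value $s_n$ is exponentially small. Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef \cite{LLTTY} proved $s_n\ge n^{-6}$ for large $d$, also under scalar shifts. Their failure probability is $O(\log^2d/\sqrt d)$, which does not tend to zero for fixed $d$.

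\begin{theorem}\label{t:digraph}
Fix $d\ge3$ and $z\in\C\setminus\{d\}$. There is $C=C(d,z)$ such that, with probability tending to one, $s_n(\mathcal A_{n,d}-zI)\ge n^{-C}$. If $|z|<\sqrt d$, then with probability tending to one,
\[
s_n(\mathcal A_{n,d}-zI)\ge\frac1{n(\log n)^{C}}.
\]
\end{theorem}

The disc $|z|<\sqrt d$ is the bulk of the oriented Kesten--McKay law, where the expected order of $s_n$ is $1/n$. The assumption $d\ge3$ is necessary, since $\mathcal A_{n,2}$ is singular with probability tending to one.

\begin{remark}
We do not obtain a useful rate for the failure probability in either theorem, and we do not prove an upper bound on $s_n$ matching Theorem \ref{t:digraph}.
\end{remark}

\subsection{Further discussion of related work.}
Rudelson and Vershynin \cite{RVhaar} proved polynomial invertibility under Haar unitary perturbations, and Theorem \ref{t:tech} below is a sparse and discrete counterpart. Ben Arous and Dang \cite{BD} studied a diagonal matrix plus one random permutation. Cook \cite{Cook} and Basak, Cook and Zeitouni \cite{BCZ} treated regular digraphs and sums of permutations with growing degree. We also recall a 2026 preprint of He and Huang, which derives the oriented Kesten--McKay law from a small ball estimate for scalar shifts, using transpositions and finite fields. We were unable to consult it, so we do not compare bounds, and nothing below depends on it. Perturbations chosen after reading the input, as in \cite{Colbrook,DMMM}, address a different problem.

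Several ingredients have a history. Switchings are standard for regular digraphs \cite{Cook,LLTTY}, and our use of them parallels invertibility via distance \cite{RV}. Section \ref{s:anti} follows the idea of Backhausz and Szegedy \cite{BS} of deriving entropy inequalities for almost eigenvectors by counting graphs. Section \ref{s:digraph} refines the argument that turns vertex expansion into spread of kernel vectors \cite{GMM}.

\section{Overview of the Techniques.}

Let $\pi_1,\dots,\pi_d$ be independent uniform permutations of $[n]$, and let $(P_lx)_a=x_{\pi_l(a)}$. Fix signs $\sigma_l\in\{\pm1\}$ with $\sigma_1=\sigma_2=\sigma_3=1$, and put
\[
S=\sum_{l=1}^d\sigma_lP_l,\qquad M=A+S.
\]
The vectors $M\one$ and $M^T\one$ are deterministic, so the noise cannot help if one of them vanishes. Our main technical result needs no other assumption on a bounded $A$.

\begin{theorem}\label{t:tech}
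Let $d\ge3$, $K\ge1$, $\beta,\delta\in(0,1)$ and $\gamma=500\log(2K\log d)/\log d$. There are $c>0$ and $n_0$ such that the following holds for $n\ge n_0$. If $A\in\C^{n\times n}$ is deterministic, $\|A\|\le K\sqrt d$, and $\|M\one\|_2,\|M^T\one\|_2\ge\beta\sqrt n$, then
\[
\Pb\big(s_n(M)\ge c\,n^{-1-\gamma}\big)\ge1-\delta.
\]
\end{theorem}

\subsection{Invertibility via a transposition.}
Let $x=M^{-1}(e_i-e_j)$. Exchanging $\pi_1(i)$ and $\pi_1(j)$ preserves the law of $M$ and replaces $x$ by $x/r_{ij}$, where
\[
r_{ij}=1-x_{\pi_1(i)}+x_{\pi_1(j)}.
\]
Suppose $|r_{ij}|$ is rarely much smaller than the typical difference between coordinates of $x$. Then those differences are $O(1)$ for $x/r_{ij}$, and hence also for $x$.

As a function of $j$, the number $r_{ij}$ involves a column of $M^{-1}$, a row of $M^{-1}$, and the entry $(M^{-1})_{\pi_1(j),j}$, over which we have no control. That entry cancels in $r_{ij}-r_{i'j}$. We are left to prove anti-concentration of $x_{\pi_1(j)}+y_j$ over $j$, for all $x,y$ such that $Mx$ and $M^Ty$ lie in given subspaces of bounded dimension.

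\subsection{Anti-concentration via entropy.}
We round $x$ and $y$ to a fine lattice. The rounded $x$ nearly determines $Ax$, and therefore $Sx$. This is the only way $A$ enters the argument, so it can be dense and arbitrary. In each row, the values of $x$ at $d-1$ neighbors now nearly determine the last one. Counting the permutations compatible with this constraint gives three inequalities. Two of them show that the coordinates of $x$ have no heavy atom. The third bounds the mutual information between $x_{\pi_1(j)}$ and $y_j$, independently of the mesh. Hence $y_j$ cannot cancel $x_{\pi_1(j)}$.

\subsection{Outline of the paper.}
Section \ref{s:prelim} collects tools and Section \ref{s:model} defines the perturbation. Section \ref{s:steep} compares the largest coordinates of a solution with its typical ones. Sections \ref{s:anti} and \ref{s:switch} carry out the two steps above. Theorems \ref{t:tech} and \ref{t:main} are proved in Section \ref{s:whole}, and Theorem \ref{t:digraph} in Section \ref{s:digraph}.

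\section{Preliminaries.}\label{s:prelim}

\subsection{Notation.}
The parameters $d,K,\gamma$ are as in Theorem \ref{t:tech}, and $p=(1+\gamma)/2$. Constants may depend on all fixed parameters unless stated otherwise. We take $n$ large. All estimates are uniform in $A$ and in the deterministic subspaces that appear. The matrix $M^T$ has the same form as $M$, so results about $M$ apply to it too.

We write $\GG$ for the Gaussian integers, $H$ for Shannon entropy and $I$ for mutual information. Logarithms are natural. For $x\in\C^n$, let $x_1^*\ge\dots\ge x_n^*$ be the moduli of its coordinates, and set
\[
\|x\|_*=\max_k\,(k/n)^p\,x_k^*,\qquad \scl(x)=\min_{c\in\C}\|x-c\one\|_*.
\]
Both quantities are absolutely homogeneous, and $\|x\|_2\le Cn^p\|x\|_*$ since $p>1/2$. We call $x$ \emph{tame} if $\|x\|_*\le1$. We use the deterministic subspaces
\[
V_{ij}=\spn(\one,M\one,e_i-e_j),\qquad W_{ij}=\spn(\one,M^T\one,e_i-e_j).
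\]

\subsection{Spectral gap.}
Bordenave and Collins \cite{BC} proved that independent uniform permutation matrices, restricted to $\one^\perp$, are strongly asymptotically free in probability. In particular, for any fixed signs, the norm of $\sum_l\pm P_l$ on $\one^\perp$ converges in probability to $2\sqrt{d-1}$. Let $\cE$ be the event that $S$ and $\sum_lP_l$ both have norm at most $\min(2\sqrt d,0.98d)$ on $\one^\perp$. As $d\ge3$, we have $\Pb(\cE)\to1$.

\begin{lemma}\label{l:poincare}
On $\cE$, every $f:[n]\to\mathbb R$ satisfies
\[
\frac1{n^2}\sum_{j,j'}|f(j)-f(j')|\le 30\cdot\frac{1}{nd^2}\sum_{a,l,l'}|f(\pi_l(a))-f(\pi_{l'}(a))|.
\]
\end{lemma}
\begin{proof}
By integrating over level sets, we may assume $f$ is the indicator of a set of density $u$. The left side is $2u(1-u)$. The average on the right is $2u-2\|\sum_lP_lf\|_2^2/(nd^2)$, which is at least $2u(1-u)(1-0.98^2)$.
\end{proof}

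\subsection{Neighborhoods.}
For $T\subset[n]$ let $N(T)=\bigcup_l\pi_l^{-1}(T)$.

\begin{lemma}\label{l:nbhd}
Let $T,B\subset[n]$ be deterministic, with $|T|=m\le n/2$ and $|B|\le2dm$. For every $r\ge0$,
\[
\Pb\big(|N(T)\setminus B|\le dm-r\big)\le(12d)^{dm}(m/n)^r.
\]
\end{lemma}
\begin{proof}
Reveal the $dm$ values $\pi_l^{-1}(j)$, $j\in T$, one at a time. Given the past, each falls in $B$ or repeats an earlier value with probability at most $3dm/(n-m)\le6dm/n$. The event requires $\lceil r\rceil$ such steps, and their positions can be chosen in at most $2^{dm}$ ways.
\end{proof}

\subsection{Counting by entropy.}
We use two elementary facts; see \cite[Chapter 11]{CT} for the second.
\begin{itemize}
\item[(C1)] Let $q_1,\dots,q_m$ be non-negative functions on a countable set, each with sum at most $1$. Then at most $e^\ell$ sequences $(a_i)$ satisfy $\prod_iq_i(a_i)\ge e^{-\ell}$.
\item[(C2)] If the empirical law $\nu$ of a sequence of length $n$ has $s$ atoms, with multiplicities $N_a$, then $(n+1)^{-s}e^{nH(\nu)}\le n!/\prod_aN_a!\le e^{nH(\nu)}$.
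\end{itemize}

\section{Oblivious Perturbation Model.}\label{s:model}

\begin{definition}\label{d:model}
Take $\sigma_l=(-1)^l$ for $l\ge4$. Let $D_1,D_2$ be diagonal matrices of independent random signs, independent of $S$. The perturbation is $R=D_1SD_2/(2\sqrt d)$.
\end{definition}

With these signs $S\one=S^T\one=s\one$, where $s=3$ for odd $d$ and $s=4$ for even $d$. Thus $\|R\|\le1$ on $\cE$. We first show that any sparse perturbation must lose in the exponent as $\e$ decreases.

\begin{proposition}\label{p:lower}
Let $d\ge2$ and $n\ge4d$. If a $(\kappa,\e,1/2)$-perturbation has at most $d$ non-zero entries per column, then $\kappa\ge\e(1-\e)(n/4)^{\log(1/\e)/\log d}$.
\end{proposition}
\begin{proof}
Call the perturbation $R$. Let $Q$ be an independent uniform permutation matrix, and put $A=Q(I-e_1e_1^T)$, $F=Q^TR$ and $m=\lfloor\log_d(n/4)\rfloor$. Given $R$, computing $Fe_1,\dots,F^{m-1}e_1$ reveals at most $d^m\le n/4$ values of the permutation. With probability at least $3/4$, none of them equals $1$. In that case $x=\sum_{k<m}(-\e F)^ke_1$ has $x_1=1$, and $Q^T(A+\e R)x=-(-\e F)^me_1$. If also $\|R\|\le1$, the condition number is at least $(1-\e)\e^{-m}$. By averaging, some deterministic $Q$ has this property with probability at least $3/4$.
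\end{proof}

\section{Invertibility for Steep Vectors.}\label{s:steep}

This section plays the role of the usual treatment of compressible vectors. It excludes solutions whose sorted coordinates decay faster than $k^{-p}$.

\begin{proposition}\label{p:steep}
There is $\alpha=\alpha(d,K)\in(0,0.01]$ with the following property. Let $V\ni\one$ be a deterministic subspace of dimension at most $3$. With probability $1-o(1)$,
\begin{equation}\label{e:steep}
\alpha\|x\|_*\le x^*_{\lceil\alpha n\rceil}+n^{-1/2}\dist(Mx,V)\qquad\text{for all }x\in\C^n.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $\cE$ holds and $x$ violates \eqref{e:steep}. Let $k$ attain the maximum defining $\|x\|_*$, and normalize so that $x_k^*=1$. Then $x_j^*\le(k/j)^p$ for all $j$, and $\|x\|_*\le\sqrt{k/n}$. The violation forces $k\le\alpha n$ and $\dist(Mx,V)\le0.01\sqrt{dk}$.

Put $\lambda=0.35d$ and $m=\lfloor\lambda k\rfloor\ge k$. Let $T$ index the $m$ largest coordinates. Then
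\[
\|x_{T^c}\|_2^2\le\sum_{j>m}(k/j)^{2p}\le k\lambda^{-\gamma}(1+1/\gamma)\le k/(300K)^2.
\]
For the last step, $\log\lambda\ge0.04\log d$ gives $\lambda^\gamma\ge(2K\log d)^{20}$, while $1+1/\gamma\le2\log d$.

Let $\tilde x$ be $x_T$ rounded to $\xi\GG$, where $\xi=1/(300K\sqrt d)$, and extended by zero. On $\cE$ we have $\dist(Mw,V)\le3K\sqrt d\,\|w\|_2$ for all $w$, because $\one\in V$. Hence $\dist(M\tilde x,V)\le0.03\sqrt{dk}$. Also $\|M\tilde x\|_2\le Ck^p$. So there is $v$, in a fixed net of $V$ of size at most $Ck^C$, with
\begin{equation}\label{e:net}
\|S\tilde x-b\|_2\le0.04\sqrt{dk},\qquad b=v-A\tilde x.
\end{equation}
We have $\sum_{j\in T}\log(2+|\tilde x_j|/\xi)\le Ck$. By (C1) with $q(a)$ proportional to $(2+|a|/\xi)^{-3}$, the triple $(T,\tilde x,v)$ therefore belongs to a deterministic family of size at most $\binom nme^{Ck}$. We keep only triples in which $k$ coordinates of $\tilde x$ have modulus at least $1/2$.

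Fix such a triple and let $B=\{a:|b_a|\ge1/4\}$. Under \eqref{e:net}, at most $0.03dk$ rows have $|(S\tilde x-b)_a|\ge1/4$. So \eqref{e:net} is impossible unless $|B|\le2dm$. Regard each pair $(l,j)$ with $j\in T$ as an edge ending in row $\pi_l^{-1}(j)$. At least $dk$ edges have $|\tilde x_j|\ge1/2$. If one of them is the only edge in its row, and that row is outside $B$, then the row has error at least $1/4$. Thus at least $0.97dk$ edges end in $B$ or share their row, and
\[
|N(T)\setminus B|\le dm-0.48dk.
\]
By Lemma \ref{l:nbhd} and $m\le0.35dk$, the probability of a violation on $\cE$ is at most
\[
\sum_{1\le k\le\alpha n}\binom nme^{Ck}(12d)^{dm}\Big(\frac mn\Big)^{0.48dk}
\le\sum_{1\le k\le\alpha n}\Big(C'\Big(\frac kn\Big)^{0.13d}\Big)^k.
\]
This is $o(1)$ for small enough $\alpha$.
\end{proof}

We fix this $\alpha$ from now on. Call $x$ \emph{spread} if, for every $c\in\C$, at least $\alpha n$ coordinates satisfy $|x_j-c|\ge\alpha$. If \eqref{e:steep} holds, $Mx$ and $M\one$ lie in $V$, and $\scl(x)=1$, then $x$ is spread.

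\section{Anti-concentration for Spread Vectors.}\label{s:anti}

In this section $V,W$ are deterministic subspaces of dimension at most $3$. Our goal is the following.

\begin{proposition}\label{p:anti}
For $\eta\in(0,1)$ and $\Lambda\ge1$ there is $\tau=\tau(\eta,\Lambda)>0$ such that the following holds on $\cE$, outside an event of probability $e^{-cn}$. If $x,y$ are tame, $Mx\in V$, $M^Ty\in W$, and $x$ is spread, then
\[
\big|\{j:|x_{\pi_1(j)}+\Lambda y_j-t|\le\tau\}\big|\le\eta n\qquad\text{for all }t\in\C.
\]
\end{proposition}

\subsection{Three entropy inequalities.}
A \emph{$\tau$-rounding} of $x$ is any $\tilde x\in(\tau\GG)^n$ with $\|x-\tilde x\|_\infty\le3\tau$. Given the permutations and roundings $\tilde x,\tilde y$, let $J$ be uniform in $[n]$ and put $X_l=\tilde x_{\pi_l(J)}$ and $Y=\tilde y_J$. Entropies refer to the randomness of $J$ only. Each $X_l$ is distributed according to the empirical law $\mu$ of $\tilde x$.

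\begin{lemma}\label{l:entropy}
There is $C_1$, depending only on $d$ and $K$, such that for fixed $\tau,\theta\in(0,1)$ the following holds with probability at least $1-e^{-cn}$. For all tame $x,y$ with $Mx\in V$ and $M^Ty\in W$, and all their $\tau$-roundings,
\begin{align}
&\E_J\max_l\log\frac1{\mu(X_l)}\le H(\mu)+C_1,\label{e:E1}\\
&I(X_1;Y)\le C_1,\label{e:E2}\\
&Z:=\sup_{t\in\tau\GG}\sum_{a,b,c}\big(\mu(a)\mu(b)\mu(c)\big)^{2/3}e^{-\theta|a+b+c-t|^2/\tau^2}\ge e^{-C_1\theta}.\label{e:E3}
\end{align}
\end{lemma}

\begin{proof}
We count the tuples $(\pi_l)$ that admit a violation. Three observations are used throughout.

First, let $g=1/(4p+1)$. By tameness, $|X_l|,|Y|\le n^{gp}+3$ for all but $2n^{1-g}$ values of $J$. So the law of $(X_l,Y)$ has $O(n^{1-g})$ atoms, all in a fixed set of polynomial size. There are $e^{o(n)}$ such laws, and we may fix them for all $l$. The two bounds in (C2) then agree up to a factor $e^{o(n)}$.

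Second, $Mx$ is within $\tau$ of a point $v$ of a fixed net in $V$ of polynomial size. Let $h\in(\tau\GG)^n$ be nearest to $v-A\tilde x$. As $\|M\|\le K\sqrt d+d$,
\begin{equation}\label{e:h}
\|S\tilde x-h\|_2\le C_2\tau\sqrt n,
\end{equation}
where $C_2$ depends only on $d,K$. Given $\tilde x$, there are polynomially many choices of $h$. By a volume bound, there are then at most $e^{C_0n}$ choices of the lattice vector $S\tilde x$, where $C_0$ depends only on $d,K$. The same holds for $S^T\tilde y$.

Third, suppose $\tilde x,\tilde y,P_l\tilde x,P_l^T\tilde y$ are given. Label row $a$ by $((P_l\tilde x)_a,\tilde y_a)$ and column $j$ by $(\tilde x_j,(P_l^T\tilde y)_j)$. The permutation $\pi_l$ preserves labels, so by (C2) there are at most $n!\,e^{-nH(X_l,Y)+o(n)}$ choices for it. If only $\tilde x$ and $P_l\tilde x$ are given, there are at most $n!\,e^{-nH(\mu)+o(n)}$.

\smallskip\noindent\emph{Proof of \eqref{e:E1}.}
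Write $H=H(\mu)$. Choose $\tilde x$, then $S\tilde x$, then an index $l$ attaining the maximum in each row. This can be done in at most $e^{n(H+C_0+\log d)}$ ways. If \eqref{e:E1} fails, the other $(d-1)n$ entries $a$ of the vectors $P_l\tilde x$ have $\sum\log(1/\mu(a))\le n((d-1)H-C_1)$. We count them by (C1). Together with $S\tilde x$, they determine every $P_l\tilde x$. By the third observation, the fraction of such tuples is at most $\exp(n(C_0+\log d-C_1+o(1)))$.

\smallskip\noindent\emph{Proof of \eqref{e:E2}.}
Let $I_l=I(X_l;Y)$ and $\bar H=H+H(Y)$, and let $l_0$ minimize $I_l$. Choose $\tilde x,\tilde y,S\tilde x,S^T\tilde y$ in at most $e^{n(\bar H+2C_0)}$ ways. For $l\ne l_0$, apply (C1) to the conditional laws. There are at most $e^{nH(X_l|Y)}$ choices of $P_l\tilde x$ and $e^{nH(Y|X_l)}$ choices of $P_l^T\tilde y$, so $e^{n(\bar H-2I_l)}$ in total. The two vectors for $l_0$ are now determined. Since $H(X_l,Y)=\bar H-I_l$, the fraction of tuples is at most $e^{n(F+o(1))}$, where
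\[
F=\bar H+2C_0+\sum_{l\ne l_0}(\bar H-2I_l)-\sum_l(\bar H-I_l)=2C_0+I_{l_0}-\sum_{l\ne l_0}I_l.
\]
As $d\ge3$, we have $F\le2C_0-\max_lI_l$. This is at most $2C_0-C_1$ when \eqref{e:E2} fails.

\smallskip\noindent\emph{Proof of \eqref{e:E3}.}
Choose $\tilde x$, $h$ and $P_l\tilde x$ for $l\ge4$, in at most $e^{n(d-2)H+o(n)}$ ways. Put $t=h-\sum_{l\ge4}\sigma_lP_l\tilde x$ and
\[
q_i(a,b,c)=Z^{-1}\big(\mu(a)\mu(b)\mu(c)\big)^{2/3}e^{-\theta|a+b+c-t_i|^2/\tau^2}.
\]
Each $q_i$ has sum at most $1$. By \eqref{e:h} and (C1), there are at most $\exp(n(2H+\theta C_2^2+\log Z))$ choices of $(P_1\tilde x,P_2\tilde x,P_3\tilde x)$. If \eqref{e:E3} fails, the fraction of tuples is therefore at most $\exp(n(\theta C_2^2-\theta C_1+o(1)))$.

All three fractions are exponentially small for $C_1=2C_0+\log d+C_2^2+1$.
\end{proof}

\subsection{Absence of heavy atoms.}
By \eqref{e:E1}, a single heavy atom forces bounded entropy. A law of bounded entropy consists of well separated atoms at some scale. At that scale, \eqref{e:E3} is a near equality in Young's inequality, which is impossible for a spread vector.

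\begin{lemma}\label{l:atoms}
For $\eta_0\in(0,1)$ there is $\tau_0\in(0,1)$ such that the following holds on $\cE$, outside an event of probability $e^{-cn}$. Let $x$ be tame and spread with $Mx\in V$, and let $\mu_0$ be the empirical law of its nearest rounding to $\tau_0\GG$. Then $\max_a\mu_0(a)\le\eta_0$.
\end{lemma}

\begin{proof}
Put $\chi=\alpha(1-e^{-\alpha^2/8})/2$ and $\delta_0=(\chi/100)^2$. Choose $r$ so that a standard Gaussian vector in the plane has norm above $r$ with probability at most $\chi$. Choose $\theta\in(0,1)$, then $\Delta\ge1$, then $\zeta\in(0,1)$, so that
\[
e^{-C_1\theta}>1-\frac{\delta_0}3,\qquad
\sum_{g\in\GG,\,|g|>\Delta}e^{-\theta|g|^2}\le\frac{\delta_0}3,\qquad
3\zeta^{2/3}\sum_{g\in\GG}e^{-\theta|g|^2}\le\frac{\delta_0}3.
\]
Set $H_0=\log(1/\eta_0)+60C_1/\eta_0$, $L=\lceil e^{H_0/\zeta}\rceil$ and $\Theta=2\Delta+3$. Finally, take $\tau_0$ with
\[
\tau_0\Theta^{L^2}\le\min\big(\alpha/12,\ \chi/(10r\Delta)\big).
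\]
We work on the event that Lemma \ref{l:entropy} holds for all meshes $\tau_0\Theta^m$, $0\le m<L^2$, and use it with $y=0$. Suppose $\mu_0$ has an atom of mass greater than $\eta_0$.

\smallskip\noindent\emph{Step 1: bounded entropy.}
Let $f(j)=\log(1/\mu_0(a))$, where $a$ is the rounded value of $x_j$. By \eqref{e:E1}, $\E_J|f(\pi_l(J))-f(\pi_{l'}(J))|\le2C_1$ for all $l,l'$. By Lemma \ref{l:poincare}, the average of $|f(j)-f(j')|$ is at most $60C_1$. Restricting $j'$ to the heavy atom gives $H(\mu_0)\le H_0$.

\smallskip\noindent\emph{Step 2: separated atoms.}
By Markov's inequality, the atoms of mass at least $e^{-H_0/\zeta}$ carry total mass at least $1-\zeta$. There are at most $L$ of them. So for some $\tau=\tau_0\Theta^m$ with $0\le m<L^2$, none of their pairwise distances lies in $(\tau,\Theta\tau]$. They then form clusters of diameter at most $\tau$, at distance more than $\Theta\tau$ from each other. Round one representative of each cluster to $\tau\GG$, and give this value to all coordinates in the cluster. Round the other coordinates to the nearest point of $\tau\GG$. This is a $\tau$-rounding of $x$. Its law $\mu$ gives mass at least $1-\zeta$ to a set $U$ whose points are more than $2\Delta\tau$ apart.

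\smallskip\noindent\emph{Step 3: near equality in Young's inequality.}
For non-negative $f_1,f_2,f_3$ and any $u$, H\"older's inequality gives
\[
\sum_{a+b+c=u}\big(f_1(a)f_2(b)f_3(c)\big)^{2/3}\le\big(\|f_1\|_1\|f_2\|_1\|f_3\|_1\big)^{2/3}.
\]
Choose $t$ for which the sum in \eqref{e:E3} exceeds $1-\delta_0/3$. By this inequality, the triples with $|a+b+c-t|>\Delta\tau$ contribute at most $\delta_0/3$, and so do the triples outside $U^3$. Let $\Omega$ be the set of remaining triples. In $\Omega$, any two coordinates determine the third. So $\nu_1=\mu(b)\mu(c)$, $\nu_2=\mu(a)\mu(c)$ and $\nu_3=\mu(a)\mu(b)$ are measures on $\Omega$ of mass at most $1$, and
\[
1-\delta_0\le\sum_\Omega(\nu_1\nu_2\nu_3)^{1/3}\le\Big(\sum_\Omega\sqrt{\nu_1\nu_3}\Big)^{2/3}.
\]
Hence $\sum_\Omega\sqrt{\nu_1\nu_3}\ge1-2\delta_0$. By Cauchy--Schwarz, $\nu_1$ and $\nu_3$ have mass at least $1-4\delta_0$, and $\|\nu_1-\nu_3\|_1\le4\sqrt{\delta_0}$.

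For $|w|\le r$, let $\varphi(a)=\exp(\mathrm i\operatorname{Re}(\bar wa))$ and $\hat\mu(w)=\sum_a\mu(a)\varphi(a)$. The integral of $\varphi(c)$ against $\nu_1$ is within $4\delta_0$ of $\hat\mu(w)$. Its integral against $\nu_3$ is within $4\delta_0+r\Delta\tau$ of $\varphi(t)\overline{\hat\mu(w)}{}^{\,2}$. Therefore
\begin{equation}\label{e:fourier}
|\hat\mu(w)|-|\hat\mu(w)|^2\le8\delta_0+4\sqrt{\delta_0}+r\Delta\tau<\chi/4\qquad(|w|\le r).
\end{equation}

Now let $X,X'$ be independent with law $\mu$. Since $x$ is spread and $6\tau\le\alpha/2$, we have $|X-X'|\ge\alpha/2$ with probability at least $\alpha$. The Gaussian average of $|\hat\mu|^2$ is thus $\E e^{-|X-X'|^2/2}\le1-2\chi$. So $|\hat\mu|^2\le1-\chi$ somewhere in the disc $|w|\le r$. As $\hat\mu(0)=1$, there is a point of the disc where $|\hat\mu|^2=1-\chi$. At that point the left side of \eqref{e:fourier} is at least $\chi/4$, a contradiction.
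\end{proof}

\begin{proof}[Proof of Proposition \ref{p:anti}]
Choose $\eta_0$ with $\eta\log(1/(49\Lambda^2\eta_0))>C_1+\log2$. Let $\tau=\tau_0$ be given by Lemma \ref{l:atoms}, and use nearest roundings. If the conclusion fails, the event $|X_1+\Lambda Y-t|\le3\Lambda\tau$ has probability greater than $\eta$. A disc of this radius contains at most $49\Lambda^2$ lattice points. So the same event has probability at most $49\Lambda^2\eta_0$ under the product of the two marginal laws. The data processing inequality for relative entropy gives
\[
I(X_1;Y)\ge\eta\log\frac1{49\Lambda^2\eta_0}-\log2>C_1,
\]
contradicting \eqref{e:E2}.
\end{proof}

\section{Typical Entries of the Inverse.}\label{s:switch}

Assume for now that $M$ is invertible for \emph{every} choice of the permutations. Put
\[
G=M^{-1},\qquad x^{ij}=G(e_i-e_j),\qquad y^{ij}=G^T(e_i-e_j).
\]

\begin{proposition}\label{p:typical}
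For every $\delta\in(0,1)$ there is $B=B(d,K,\delta)$ such that, for an independent uniform pair $(i,j)\in[n]^2$, we have $\Pb(\scl(x^{ij})>B)\le\delta$.
\end{proposition}

\begin{proof}
Write $\pi=\pi_1$, $\rho(i,j)=\scl(x^{ij})$ and $\rho'(i,j)=\scl(y^{ij})$. Exchanging $\pi(i)$ and $\pi(j)$ gives the matrix $M'=M-(e_i-e_j)(e_{\pi(i)}-e_{\pi(j)})^T$. Given $(i,j)$, it has the same law as $M$. We have $M'x^{ij}=r_{ij}(e_i-e_j)$, where
\begin{equation}\label{e:r}
r_{ij}=1-G_{\pi(i),i}-G_{\pi(j),j}+G_{\pi(i),j}+G_{\pi(j),i}.
\end{equation}
Here $r_{ij}\ne0$, since $M'$ is invertible and $r_{ii}=1$. Consequently,
\begin{equation}\label{e:switch}
\Pb\big(\rho(i,j)>B\big)=\Pb\big(\rho(i,j)>B|r_{ij}|\big).
\end{equation}
Let $\eta=(\delta/24)^2$. It suffices to show that, with probability $1-o(1)$, the set $\cB=\{(i,j):\rho(i,j)>B|r_{ij}|\}$ has density at most $12\sqrt\eta$.

Call a pair \emph{good} if \eqref{e:steep} holds for $V_{ij}$. By Proposition \ref{p:steep} and Markov's inequality, with probability $1-o(1)$ all but an $\eta/2$ fraction of pairs are good. We apply Proposition \ref{p:anti} to all $n^4$ choices of $(V_{ii'},W_{kk'})$, for two constant values of $\Lambda$ specified below. After centering and rescaling, it gives the following statement.
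\begin{itemize}
\item[($\star$)] Let $(i,i')$ be good and $x=x^{ii'}$. Let $y$ be $0$ or some $y^{kk'}$, with $\scl(y)\le\Lambda\scl(x)$. Then for every $t$, at most $\eta n$ indices $j$ satisfy $|x_{\pi(j)}+y_j-t|<\tau(\eta,\Lambda)\scl(x)$.
\end{itemize}
Fix a realization for which all this holds, together with its analogue for $M^T$.

\smallskip\noindent\emph{Step 1: a common scale.}
Choose $i,i',k,k'$ independently and uniformly, and consider
\[
Q=x^{ii'}_k-x^{ii'}_{k'}=y^{kk'}_i-y^{kk'}_{i'}.
\]
By the definition of $\scl$, we have $|Q|\le2\eta^{-p}\rho(i,i')$ except with probability $2\eta$. By ($\star$) with $y=0$, we have $|Q|\ge\tau(\eta,1)\rho(i,i')$ except with probability $3\eta/2$. The same bounds hold for $\rho'(k,k')$. Thus, except with probability $7\eta$, the numbers $\rho(i,i')$ and $\rho'(k,k')$ agree up to the factor $L=2\eta^{-p}/\tau(\eta,1)$.

By averaging, some value $\Gamma$ of $\rho'$ satisfies $\Gamma/L\le\rho\le L\Gamma$ on all but a $7\eta$ fraction of pairs. It follows that $\rho'\le L^2\Gamma$ on all but a $14\eta$ fraction.

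\smallskip\noindent\emph{Step 2: decoupling.}
Put $\tau=\tau(\eta,L^3)$ and $B=2L^2/\tau$. Let $\cB'$ consist of the pairs in $\cB$ with $\rho\le L\Gamma$, and let $b$ be its density. On $\cB'$ we have $|r_{ij}|<L\Gamma/B$. By Cauchy--Schwarz, at least a $b^2$ fraction of triples $(i,i',j)$ have both $(i,j)$ and $(i',j)$ in $\cB'$.

All but a $22\eta$ fraction of pairs $(i,i')$ are good and satisfy $\rho(i,i')\ge\Gamma/L$ and $\rho'(\pi(i),\pi(i'))\le L^2\Gamma$. Fix such a pair, and set $x=x^{ii'}$ and $y=y^{\pi(i)\pi(i')}$. Then $\scl(y)\le L^3\scl(x)$. By \eqref{e:r},
\[
r_{ij}-r_{i'j}=x_{\pi(j)}+y_j-t,\qquad t=G_{\pi(i),i}-G_{\pi(i'),i'}.
\]
If $(i,j),(i',j)\in\cB'$, this has modulus less than $2L\Gamma/B\le\tau\scl(x)$. By ($\star$), at most $\eta n$ indices $j$ have this property. Hence $b^2\le23\eta$, and $\cB$ has density at most $7\eta+\sqrt{23\eta}\le12\sqrt\eta$.
\end{proof}

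\section{Invertibility on the Whole Sphere and Condition Number.}\label{s:whole}

The next lemma passes from typical entries to the norm. It is the only step that loses more than a constant factor relative to the order $1/n$.

\begin{lemma}\label{l:whole}
Assume the hypotheses of Theorem \ref{t:tech}, and that $M$ is always invertible. Let $\Xi=\Xi(n)\ge1$. Suppose that for each $(i,j)$, with probability $1-o(1)$ uniformly in $(i,j)$,
\begin{equation}\label{e:Xi}
\|x\|_2\le\Xi\big(\sqrt n\,x^*_{\lceil\alpha n\rceil}+\dist(Mx,V_{ij})\big)\qquad\text{for all }x\in\C^n,
\end{equation}
and likewise for $M^T$ and $W_{ij}$. Then $\Pb(s_n(M)\ge c/(n\Xi^2))\ge1-\delta$.
\end{lemma}

\begin{proof}
For $t\in\C$ we have $\beta\sqrt n|t|\le\|Mx\|_2+\|M\|\|x-t\one\|_2$. Hence
\begin{equation}\label{e:const}
\|x\|_2\le C\big(\|Mx\|_2+\|x-t\one\|_2\big),
\end{equation}
and the same holds for $M^T$.

Apply Proposition \ref{p:typical} with $\alpha\delta/4$ in place of $\delta$, and use Markov's inequality. With probability at least $1-\delta/2-o(1)$, more than a $1-\alpha$ fraction of pairs satisfy both \eqref{e:Xi} and $\scl(x^{ij})\le B$. For such a pair, there is $t$ with $(x^{ij}-t\one)^*_{\lceil\alpha n\rceil}\le\alpha^{-p}B$, and $M(x^{ij}-t\one)\in V_{ij}$. So \eqref{e:Xi} and \eqref{e:const} give $\|x^{ij}\|_2\le C\Xi\sqrt n$.

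We may also assume that the analogue of \eqref{e:Xi} holds for $M^T$ and $W_{11}$. Let $u$ be a unit vector with $\|M^Tu\|_2=s_n(M)$. We may suppose $s_n(M)\le c_0/\Xi$ for a small constant $c_0$, as otherwise we are done. By \eqref{e:const}, $\|u-u_i\one\|_2\ge c$ for every $i$. Also $\dist(M^T(u-u_i\one),W_{11})\le s_n(M)$. So for every $i$, at least $\alpha n$ indices $j$ satisfy $|u_i-u_j|\ge c/(2\Xi\sqrt n)$. Some pair $(i,j)$ has both properties, and for it
\[
\frac{c}{2\Xi\sqrt n}\le|u_i-u_j|=|(M^Tu)^Tx^{ij}|\le s_n(M)\cdot C\Xi\sqrt n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tech}]
The matrices $A$ for which some realization of $M$ is singular form a nowhere dense set. Moving $A$ by at most $n^{-2-\gamma}$ within the ball of radius $K\sqrt d$, and halving $\beta$, we may assume that $M$ is always invertible. This changes $s_n$ by at most $n^{-2-\gamma}$. Proposition \ref{p:steep} and $\|x\|_2\le Cn^p\|x\|_*$ give \eqref{e:Xi} with $\Xi=Cn^{\gamma/2}$. Now apply Lemma \ref{l:whole}.
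\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
With $R$ as in Definition \ref{d:model},
\[
A+\e R=\frac{\e}{2\sqrt d}\,D_1MD_2,\qquad M=\frac{2\sqrt d}{\e}D_1AD_2+S.
\]
Given $D_2$, the coordinates of $M\one$ are independent, and each has the form $s\pm w$ with $s\ge3$ and a random sign. Each thus has modulus at least $3$ with probability at least $1/2$. So $\|M\one\|_2\ge\sqrt n$ with probability $1-o(1)$, and likewise for $M^T\one$. Condition on $D_1,D_2$ and apply Theorem \ref{t:tech} with $K=2/\e$ and failure probability $\delta/2$. On $\cE$ we also have $\|R\|\le1$ and $\|A+\e R\|\le2$.
\end{proof}

\section{Regular Digraphs.}\label{s:digraph}

In this section all $\sigma_l$ equal $1$. For scalar shifts in the bulk, we improve $\Xi$ to a power of $\log n$.

\begin{proposition}\label{p:bulk}
Fix $|z|<\sqrt d$ and take $K=1$. Let $M=S-z'I$, where $z'$ is deterministic and $|z'-z|\le n^{-p-2}$. Then the hypothesis \eqref{e:Xi} of Lemma \ref{l:whole} holds with $\Xi=(\log n)^C$.
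\end{proposition}

If $z\ne0$, let $l$ range over $0,\dots,d$, let $\pi_0$ be the identity, and put
\[
D=d,\qquad b_0=-z,\qquad \omega_0=\frac{d-|z|^2}{d^2-|z|^2},\qquad b_l=1,\quad \omega_l=\frac{d-1}{d^2-|z|^2}\quad(l\ge1).
\]
If $z=0$, let $l$ range over $1,\dots,d$, and put $D=d-1$, $b_l=1$ and $\omega_l=1/d$. In both cases the weights $\omega_l$ are positive and sum to $1$, and $((S-zI)x)_a=\sum_lb_lx_{\pi_l(a)}$. Let $\bar N(T)=\bigcup_l\pi_l^{-1}(T)$, over this range of $l$. The proof rests on the fact that the same number $D$ appears in the next two lemmas.

\begin{lemma}\label{l:expand}
There is $C_3=C_3(d)$ such that, for fixed $i,j$, with probability $1-o(1)$ every set $T$ with $1\le|T|\le n/2$ satisfies
\[
|\bar N(T)\setminus\{i,j\}|\ge\Big(D-\frac{C_3}{\log(n/|T|)}\Big)|T|.
\]
\end{lemma}
\begin{proof}
Let $k=|T|$. If $z\ne0$, set $B=T\cup\{i,j\}$ and $k'=|T\setminus\{i,j\}|$. If $z=0$, set $B=\{i,j\}$ and $k'=k$. In either case, failure means that the integer $dk-|N(T)\setminus B|$ exceeds $k'+C_3k/\log(n/k)$. There are at most $2\binom n{k'}\le2e^k(n/k)^{k'}$ sets with given $k,k'$. By Lemma \ref{l:nbhd}, the total failure probability is at most $\sum_kC^k\min(k/n,e^{-C_3k})$, with $C=C(d)$. For large $C_3$, this tends to zero by dominated convergence.
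\end{proof}

\begin{lemma}\label{l:row}
There is $c_1\in(0,1/2)$ with the following property. Let $\max_l|w_l|=1$, and put $s=\sum_lb_lw_l$ and $E=D\sum_l\omega_l|w_l|^2$. Then $E\ge1-|s|/c_1$. Moreover, either $E\ge1+c_1-|s|/c_1$, or $c_1\le|w_l|\le1-c_1$ for some $l$.
\end{lemma}
\begin{proof}
Under the constraints $s=0$ and $|w_l|=1$, Cauchy--Schwarz shows that the minimum of $E$ is
\[
D\Big(\omega_l+\frac{|b_l|^2}{\sum_{m\ne l}|b_m|^2/\omega_m}\Big).
\]
Substituting the weights, this equals $1$ for every $l$. For general $s$, changing a coordinate other than $l$ by $O(|s|)$ reduces to this case, so $E\ge1-O(|s|)$.

At a minimizer, $|w_m|$ is proportional to $|b_m|/\omega_m$ for $m\ne l$. If $l=0$, then $|w_1|=|z|/d$. If $l\ge1$, then $0<|w_m|\le1/(d-1)$ for $m\notin\{0,l\}$. So every minimizer has a coordinate with modulus in $(0,1)$. If the second assertion failed for a sequence $c_1\to0$, a limit point would have $s=0$, $E\le1$ and all moduli in $\{0,1\}$, which is impossible.
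\end{proof}

\begin{proof}[Proof of Proposition \ref{p:bulk}]
Assume \eqref{e:steep} for $V_{ij}$ and the conclusion of Lemma \ref{l:expand}. Normalize so that $x^*_{\lceil\alpha n\rceil}+n^{-1/2}\dist(Mx,V_{ij})\le1$. Then $x_k^*\le\alpha^{-1}(n/k)^p$. The level sets $T_t=\{k:|x_k|>t\}$ therefore satisfy $|T_t|\le n(\alpha t)^{-1/p}$, and they are empty for $t\ge n^p/\alpha$. Put $m_a=\max_l|x_{\pi_l(a)}|$. For $t$ above a constant, Lemma \ref{l:expand} gives
\begin{equation}\label{e:level}
|\{a\ne i,j:m_a>t\}|\ge(D-C_4/\log t)\,|T_t|,\qquad C_4=2pC_3.
\end{equation}

Let $s=(S-zI)x$. Since $M\one$ is a multiple of $\one$ and $\|x\|_2\le Cn^p$, outside the rows $i,j$ we can write $s=\lambda\one+s'$ with $\|s'\|_2\le2\sqrt n$. Some such row has $m_a\le C$ and $|s'_a|\le C$, so $|\lambda|\le C$. Thus $\sum_{a\ne i,j}|s_a|^2\le Cn$.

Let $r\ge1$ be a large constant, and define $\psi(t)=(\log\max(t,e))^{-r}$ and $\phi(t)=t^2\psi(t)$. Let $t_1$ be large in terms of $r$. We claim that every row with $m=m_a\ge t_1$ satisfies
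\begin{equation}\label{e:rowphi}
D\sum_l\omega_l\phi(|x_{\pi_l(a)}|)\ge g(m)-\frac{|s_a|^2}{c_1^2},\qquad g(t)=\phi(t)\Big(1+\frac{c_2r-1}{\log t}\Big),
\end{equation}
where $c_2>0$ does not depend on $r$. To see this, apply Lemma \ref{l:row} to $w_l=x_{\pi_l(a)}/m$. Since $\psi$ is non-increasing, the left side is at least $\phi(m)E$. The first alternative of the lemma gives an extra $c_1\phi(m)\ge c_1r\phi(m)/\log m$. In the second alternative, the inequality $\psi((1-c_1)m)\ge\psi(m)(1+c_1r/\log m)$ gives an extra $D\omega_lc_1^3r\phi(m)/\log m$. In both cases the error term obeys
\[
\psi(m)\,m|s_a|/c_1\le\phi(m)/\log m+|s_a|^2/c_1^2.
\]
This proves \eqref{e:rowphi}.

Summed over all rows, the left side of \eqref{e:rowphi} equals $D\sum_k\phi(|x_k|)$. The function $g$ is positive and increasing on $[t_1,\infty)$. Integrating over level sets and using \eqref{e:level}, we obtain
\[
\int_{t_1}^\infty\Big(g'(t)\Big(D-\frac{C_4}{\log t}\Big)-D\phi'(t)\Big)|T_t|\,dt\le Cn.
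\]
As $t\to\infty$, the factor multiplying $|T_t|$ is $(D(c_2r-1)-C_4+o(1))\,\phi'(t)/\log t$. Choose $r$ with $D(c_2r-1)\ge C_4+2$. For large $t_1$, this factor is then at least $t(\log t)^{-r-1}$. Only $t\le n^p/\alpha$ contributes, so
\[
\|x\|_2^2\le t_1^2n+\int_{t_1}^\infty2t|T_t|\,dt\le Cn(\log n)^{r+1}.
\]
The matrix $M^T$ has the same law as $M$, so the bound holds for it as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:digraph}]
We first prove both bounds for $S$ in place of $\mathcal A_{n,d}$. The first follows from Theorem \ref{t:tech} with $A=-zI$ and $C=2+\gamma$, because $M\one=M^T\one=(d-z)\one$. For the second, choose $z'$ within $n^{-p-2}$ of $z$ that is not an eigenvalue of any realization of $S$. Apply Proposition \ref{p:bulk} and Lemma \ref{l:whole}. One more factor of $\log n$ absorbs both $|z-z'|$ and the constant depending on $\delta$.

The probability that $S$ has entries in $\{0,1\}$ is bounded below. For $d\ge3$, the law of $S$ conditioned on this event is contiguous to that of $\mathcal A_{n,d}$ \cite{Janson,MRRW}. That is, the two laws have the same events of probability tending to one. The theorem follows.
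\end{proof}

\end{document}
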